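\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newenvironment{pf}{\noindent{\bf Proof:}}{\hfill$\Box$\par\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\CP}{{\bf CP}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\St}{{\rm St}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{{\bf Smooth Lagrangian torus fibration of Calabi-Yau hypersurfaces:}\\
{\Large{\bf Projective hypersurfaces of every dimension}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use Liouville flows to construct, on every smooth hypersurface of degree $n+2$ in
$\CP^{n+1}$, a $C^\infty$ Lagrangian torus fibration over $S^n$ whose singular locus has
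codimension two. For the quintic threefold, the singular locus and the topological types of
all singular fibers are the ones predicted by W.-D. Ruan.
\end{abstract}
\tableofcontents

\section{Introduction and background}

In this paper we prove that every smooth Calabi-Yau hypersurface $X\subset\CP^{n+1}$, $n\ge2$,
has a $C^\infty$ Lagrangian torus fibration $f:X\to S^n$ with singular locus of codimension two.
The symplectic form is any K\"ahler form whose class is a multiple of the hyperplane class. For
$n\ge 3$ this covers all K\"ahler forms, the Ricci-flat ones included. Each fiber is connected and
is a finite union of isotropic submanifolds. Outside a subset of codimension three in the base,
the only singularities are nondegenerate focus-focus points. The precise statement is
Theorem~\ref{main}. Theorem~\ref{quintic} identifies every singular fiber when $n=3$.

The problem comes from the proposal of Strominger, Yau and Zaslow \cite{SYZ} that mirror
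Calabi-Yau manifolds carry dual special Lagrangian torus fibrations. Near a large complex limit,
such fibrations are now known to exist on open sets of almost full volume; see Li \cite{Li} for
the Fermat family and \cite[Theorem 3.2]{EnM} for an account of the general result. Fern\'andez de
Bobadilla and Pe{\l}ka \cite{FP} give a general construction of Lagrangian tori on such regions.
These results do not reach the singular fibers. Global fibrations without the Lagrangian condition
were built by Zharkov \cite{Z} and Gross \cite{G1}; see also the announcement of Ruddat and
Zharkov \cite{RZ}.

A global Lagrangian fibration of the Fermat type quintic was found by Ruan
\cite[Theorem 3.1]{R1}. Its singular locus has codimension one, and the map is only piecewise
smooth. In the same paper he described the fibration one would like to have: the singular locus
is a trivalent graph, and the singular fibers have three types, $I_5$, $II_{5\times5}$ and $III_5$.
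He realized this topology by a piecewise smooth map in \cite{R2}, and treated other threefolds in
\cite{R3,R4}. In \cite[Section 2]{R2} he guessed that the map can be made $C^\infty$ away from
the fibers of type $II_{5\times5}$. Casta\~no-Bernard and Matessi \cite{CM} constructed Lagrangian
fibrations on symplectic manifolds homeomorphic to the quintic. Near the negative vertices these
are again piecewise smooth, with singular locus of codimension one. Evans and Mauri \cite{EM}
found a continuous local model of the negative vertex whose singular locus is a graph.

Our method is as follows. We deform $X$ to a symplectic hypersurface which, along each stratum
of the expected singular locus, is invariant under a torus and also under translations of the
action coordinates $\mu$. Each local model has a Liouville flow $\phi_\tau$, and we put
\[
F(x)=\lim_{\tau\to\infty}e^{-\tau}\mu(\phi_\tau x).
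\]
Because of the translation invariance, these limits agree exactly on overlaps, so no seams appear.
Three ingredients are borrowed. Cutting off monomials is due to Mikhalkin \cite{M} and Abouzaid
\cite{A}. Extending a fibration inward by a Liouville flow, with the skeleton as central fiber, is
the idea of Evans and Mauri \cite{EM}. The explicit $T^{n-1}$-invariant fibrations of
Section~\ref{two} are of the kind studied by Harvey and Lawson \cite{HL} and Gross \cite{G2}.

Section 2 sets up the deformed hypersurface and its local models. Section 3 constructs $F$, which
is continuous, and smooth off the singular fibers. Section 4 turns $F$ into a $C^\infty$ map and
states the main theorem. Section 5 determines the remaining singular fibers of the quintic.
Section 6 compares the result with earlier ones and explains its limits.

\section{Local models near the large complex limit}

\subsection{Strata and models}
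Put $d=n+2$. Indices run over $\{1,\dots,d\}$, and $\R^d$ carries the maximum norm. The moment
simplex of $\CP^{n+1}=\{\sum|z_l|^2=L\}/S^1$ is
\[
\Delta=\Big\{b\in\R^d:\ b_l\ge0,\ \sum b_l=L\Big\}.
\]
The number $L>2d$ will be chosen last.

A {\it type} is a pair $\alpha=(I,J)$ of disjoint nonempty sets of indices. We write $R$ for the set
of remaining indices, and order types by inclusion. Let $S_\alpha\subset\partial\Delta$ consist of
the points whose zero coordinates are exactly those in $I$ and whose maximal coordinates are
exactly those in $J$. It is an open convex polytope of codimension $|I|+|J|-2$. We call $\alpha$
{\it regular} if $|I|=1$ or $|J|=1$. Put
\[
\Gamma=\bigcup_{|I|\ge2,\ |J|\ge2}S_\alpha,\qquad
\Gamma'=\bigcup_{|I|\ge2,\ |J|\ge3}S_\alpha,\qquad
\St_\alpha=\bigcup_{\gamma\le\alpha}S_\gamma .
\]
The sets $\Gamma$ and $\Gamma'$ are closed, of codimension two and three, and $\St_\alpha$ is open.

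Let $M_I$ have coordinates $z_i=\sqrt{\mu_i}\,e^{\ii\theta_i}\in\C$ for $i\in I$ and
$(\mu_l,\theta_l)\in\R\times\R/2\pi\Z$ for $l\notin I$, with $\omega=\sum d\mu_l\wedge d\theta_l$.
Fix a smooth function $s$ with $s(y)=y$ for $y\le\frac12$, $s'(y)>0$ for $y<1$, and $s(y)=1$ for
$y\ge1$. Let $c(y)=e^{y-1/y}$ for $y>0$ and $c(y)=0$ for $y\le0$. Then $c'\ge c$ and $c(1)=1$. The
equation
\[
\sum_{j\in J}c(\mu_j-\mu^*)=1
\]
defines a smooth function $\mu^*$ with $\max_J\mu_j-1\le\mu^*<\max_J\mu_j$. Write
$c_j=c(\mu_j-\mu^*)$ and $\sigma_j=e^{\ii d\theta_j}$, and define
\begin{gather*}
P_J=\sum_{j\in J}c_j\sigma_j,\qquad D_I=\prod_{i\in I}z_i\prod_{l\notin I}e^{\ii\theta_l},\\
\eta_I=\sum_{i<i'\ {\rm in}\ I}(1-s(\mu_i))(1-s(\mu_{i'})),\qquad
N_I=\eta_I\prod_{i\in I}\Big(\frac{\mu_i}{s(\mu_i)}\Big)^{1/2},\\
G_\alpha=D_I-\ep N_IP_J,\qquad
Y_\alpha(L)=\Big\{G_\alpha=0,\ \sum\mu_l=L\Big\}\Big/S^1 .
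\end{gather*}
Here $\ep>0$ and $S^1$ acts diagonally. The {\it local model} of type $\alpha$ is
$Y_\alpha=Y_\alpha(0)$. We also allow the symbol $\alpha=*$, meaning $I=J=\{1,\dots,d\}$. The same
formulas then define a compact subset $Y_*=Y_*(L)$ of $\CP^{n+1}$, which will replace $X$.

For a type $\alpha$, the function $G_\alpha$ is invariant under the torus $T_\alpha$ and under the
translations $t_a:\mu\mapsto\mu+a$, $a\in A_\alpha$, where
\begin{align*}
T_\alpha&=\Big\{\theta:\ \theta_j=0\ (j\in J),\ \sum\theta_l=0\Big\},\\
A_\alpha&=\{a\in\R^d:\ a_i=0\ (i\in I),\ a_j=a_{j'}\ (j,j'\in J)\}.
\end{align*}
The subspace $A^0_\alpha=\{a\in A_\alpha:\sum a_l=0\}$ acts on $Y_\alpha$. Any $b\in A_\alpha$ with
$\sum b_l=L$ identifies $Y_\alpha$ with $Y_\alpha(L)$.

For a type $\gamma=(I',J')\le\alpha$ and $\rho\ge0$ put
\[
U^\alpha_\gamma(\rho)=\Big\{\mu:\ \mu_i>\rho\ \ (i\in I\setminus I'),\quad
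\mu_j<\max_{l\in J'}\mu_l-\rho\ \ (j\in J\setminus J')\Big\}.
\]
We use the same symbol for preimages under $\mu$. The following facts are immediate from the
definitions. They hold for $\rho\ge1$, and also for $\alpha=*$ provided $L>2d\rho$.

\begin{itemize}
\item[(U1)] On $U^\alpha_\gamma(1)$, $G_\alpha$ is a positive function times $G_\gamma$. So
$Y_\alpha$ and $Y_\gamma$, taken at the same level, coincide there.
\item[(U2)] On $Y_\alpha$ we have $\min_I\mu_i<1$. Hence, if $U^\alpha_\gamma(\rho)$ and
$U^\alpha_\delta(\rho)$ meet in $Y_\alpha$, then $\gamma\cap\delta$ is a type and the intersection
is $U^\alpha_{\gamma\cap\delta}(\rho)$.
\item[(U3)] Every point of $Y_\alpha$ lies in $U^\alpha_\gamma(\rho)\cap K_\gamma(\rho)$ for some
type $\gamma\le\alpha$, where
\[
K_\gamma(\rho)=\{\mu_i\le\rho\ (i\in I'),\quad |\mu_j-\mu_{j'}|\le\rho\ (j,j'\in J')\}.
\]
This {\it core} $K_\gamma(\rho)\subset Y_\gamma$ is compact modulo $A_\gamma^0$.
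\end{itemize}
For (U3), take the $i\in I$ with $\mu_i\le\rho$ and the $j\in J$ with $\mu_j\ge\max_J\mu-\rho$.

\subsection{The models are symplectic}
For a complex function $G$, the Poisson bracket of $\re G$ and $\im G$ is
\[
\beta(G)=\sum_l\im\big(\overline{\partial_{\mu_l}G}\;\partial_{\theta_l}G\big).
\]
For $i\in I$ the summand equals $\frac12(|\partial_{z_i}G|^2-|\partial_{\bar z_i}G|^2)$. The
{\it Liouville field} of a primitive $\lambda$ of $\omega$ is defined by $\iota_Z\omega=\lambda$.

\begin{lm}\label{field}
Suppose that $G$ transforms by a character of the diagonal circle and that $\beta(G)\neq0$ on
$\{G=0,\sum\mu_l=L\}$. Then the quotient of this set by $S^1$ is a symplectic manifold. Suppose
$\sum b_l=L$ and $b_i=0$ for $i\in I$, and put $E=\sum(\mu_l-b_l)\partial_{\mu_l}$. The Liouville
field of $\sum(\mu_l-b_l)d\theta_l$ on the quotient is induced by
\begin{equation}\label{Z}
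Z\mu_l=\mu_l-b_l+\im(\bar a\,\partial_{\theta_l}G),\qquad
Z\theta_l=-\im(\bar a\,\partial_{\mu_l}G),\qquad a=-\frac{EG}{\beta(G)}.
\end{equation}
\end{lm}
\begin{pf}
Along $G=0$, the Hamiltonian fields of $\re G$ and $\im G$ are tangent to the levels of $\sum\mu_l$.
They span a symplectic plane, whose symplectic orthogonal is $\ker dG$. This gives the first claim.
The field $Z$ is the projection of $E$ to $\ker dG$ along that plane. For constant $a$, the
Hamiltonian field $\{\,\cdot\,,\im(\bar aG)\}$ sends $G$ to $a\beta(G)$, which gives (\ref{Z}).
\end{pf}

We need three families $P_t=\sum_{j\in J}\chi(\mu_j-\mu^*)\sigma_j$, $0\le t\le1$. The first two
live near $\{\sum\mu_l=L\}\subset\C^d$, with $\alpha=*$. The third lives on $M_I$ for a type $\alpha$.
\begin{itemize}
\item[(A)] $\chi(y)=(1-t)y^{d/2}+tc(y)$ and $\mu^*=0$.
\item[(B)] $\chi=c$ and $(1-t)\mu^*=t\big(\sum c(\mu_j-\mu^*)-1\big)$.
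\item[(C)] $\chi(y)=(1-t)c(y)+te^{y-1}$ and $\sum\chi(\mu_j-\mu^*)=1$.
\end{itemize}
In (B) we have $\sum c(\mu_j)>1$. By monotonicity, $\mu^*$ is therefore unique and smooth, and lies
between $0$ and its value for $t=1$. Families (A) and (B) together join $\sum z_l^d$ to the function
$P_J$ in $G_*$. In all three families $P_t$ is smooth, and its $z_i$- and $\bar z_i$-derivatives
vanish on $z_i=0$.

\begin{lm}\label{P}
In each family, $\beta(P_t)>0$ on $\{P_t=0\}$. In family {\rm(C)}, with
$E=\sum\mu_l\partial_{\mu_l}$, there is a constant $C_0$, depending only on $n$, such that
$|EP_t|\,|\partial_{\theta_l}P_t|\le C_0\,\beta(P_t)$ on $\{P_t=0\}$.
\end{lm}
\begin{pf}
Write $q_j=\mu_j-\mu^*$, $\chi_j=\chi(q_j)$, $\chi_j'=\chi'(q_j)$ and $S=\sum\chi'_j>0$. In every case
$\partial_{\mu_l}\mu^*=\kappa\chi_l'/S$ for $l\in J$, with $\kappa\in[0,1]$ independent of $l$. Hence
\[
\beta(P_t)=\frac dS\sum_{j,l}\chi_j'\chi_l'\chi_l\big(1-\kappa\re(\sigma_l\bar\sigma_j)\big).
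\]
All terms are nonnegative, and $\chi'>0$ wherever $\chi>0$. If the sum vanishes, the $\sigma_j$ with
$\chi_j>0$ are all equal, so $P_t\ne0$.

In (C) we have $\kappa=1$, $\chi'\ge\chi$ and $q_j\le1$. On $P_t=0$ this gives
\[
\beta(P_t)\ge\frac dS\sum_{j,l}\chi_j\chi_l^2\big(1-\re(\sigma_l\bar\sigma_j)\big)
=\frac dS\sum_l\chi_l^2\ge\frac1S .
\]
Since $\sum_{l\in J}\partial_{\mu_l}P_t=0$, we have
$|EP_t|=|\sum q_l\partial_{\mu_l}P_t|\le2\sum|q_l|\chi_l'$. Finally $|\partial_{\theta_l}P_t|\le d$, and
$(1+|q|)\chi'(q)$ is bounded for $q\le1$, uniformly in $t$.
\end{pf}

\begin{lm}\label{small}
Let $P_t$ be one of the three families and $K$ a compact subset of its domain. Let $N_t\ge0$ be a
smooth family of functions of $\mu$, positive wherever two of the $z_i$ vanish. Put
$G=D_I-\ep N_tP_t$. For all small $\ep$ and all $t$, we have $\beta(G)>0$ on $K\cap\{G=0\}$. In case
{\rm(C)} we also have $|EG|\,|\partial_{\theta_l}G|\le(C_0+1)\beta(G)$ there.
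\end{lm}
\begin{pf}
Take a sequence of counterexamples with $\ep\to0$, with $t$ convergent, and with the points
converging to $x$. Then $I_0=\{i:z_i(x)=0\}$ is nonempty. Write $D,N,P$ for $D_I,N_t,P_t$. Apply $E$,
any $\partial_{\theta_l}$, or $\partial_{\mu_l}$ with $l\notin I_0$, to $D/\ep$. Along the sequence,
the result is a bounded multiple of $D/\ep=NP$. Also $\partial_{\bar z_i}D=0$. So in $E(G/\ep)$,
$\partial_{\theta_l}(G/\ep)$ and $\beta(G/\ep)$, the only terms that can be unbounded are the
nonnegative terms $\frac12|\partial_{z_i}G/\ep|^2$, $i\in I_0$, of $\beta(G/\ep)$.

If $|I_0|=1$, then $|\partial_{z_i}D|/\ep\to\infty$ for $i\in I_0$. If $|I_0|\ge2$ and $P(x)\ne0$, then
$|\partial_{z_i}D|/\ep=|NP|/|z_i|\to\infty$. In both cases $\beta(G/\ep)\to\infty$, a contradiction.

There remains the case $|I_0|\ge2$, $P(x)=0$. Then $N(x)>0$ and $NP\to0$, and the $z_i$- and
$\bar z_i$-derivatives of $NP$ tend to $0$ for $i\in I_0$. Therefore
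\[
\liminf\beta(G/\ep)\ge N^2\beta(P),\qquad E(G/\ep)\to-N\,EP,\qquad
\partial_{\theta_l}(G/\ep)\to-N\partial_{\theta_l}P,
\]
with the right sides evaluated at $x$. Lemma~\ref{P} gives a contradiction.
\end{pf}

On $Y_\alpha$ we use the primitive $\lambda=\sum\mu_ld\theta_l$. For $a\in A^0_\alpha$, the constant
field $\partial_a=\sum a_l\partial_{\mu_l}$ is tangent to $Y_\alpha$, and
$t_a^*\lambda=\lambda+\iota_{\partial_a}\omega$. So the Liouville field satisfies
\begin{equation}\label{trans}
t_a^*Z=Z+\partial_a .
\end{equation}
In particular $Z\mu-\mu$ is invariant under $A_\alpha^0$.

\begin{prop}\label{symp}
There is $\ep_0>0$ such that the following holds for $0<\ep\le\ep_0$. Every $Y_\alpha$ is symplectic,
with $|Z\mu-\mu|\le C_0+1$. For every $L>2d$, $Y_*(L)$ is symplectic. Up to a constant factor in the
form, it is symplectomorphic to any smooth hypersurface $X$ of degree $d$, with any K\"ahler form
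whose class is a multiple of the hyperplane class.
\end{prop}
\begin{pf}
Apply Lemma~\ref{small}, with family (C) at $t=0$, to compact sets whose translates cover the cores
$K_\gamma(1)$. By (U1), (U3) and Lemma~\ref{field}, this proves everything but the last sentence,
with $\ep_0$ independent of $L$.

Now fix $L$. Decreasing $\ep$ moves $Y_*$ through closed symplectic submanifolds. Once $\ep$ is small
enough, apply Lemma~\ref{small} to (B) with $N_t=N_I$, and to (A) with $N_t=1-t+tN_I$. This continues
the isotopy to $\{\prod z_l=\ep\sum z_l^d\}$. Smooth hypersurfaces of degree $d$ form a connected
family, and K\"ahler forms in a given class form a convex set. Moser's theorem finishes the proof.
\end{pf}

\subsection{The torus action and the base}
For a type $\alpha$ define
\[
\nu=(\mu_l)_{l\notin J},\qquad p=(\mu_j)_{j\in J},\qquad \vartheta=(\theta_j)_{j\in J},
\]
each taken modulo the diagonal. Thus $\nu$ is the moment map of $T_\alpha$, and $(\nu,p)\in\R^n$.
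The function $|P_J|$ depends only on $(p,\vartheta)$.

\begin{lm}\label{orbit}
The map $(\nu,p,\vartheta):Y_\alpha\to\R^n\times T^{|J|-1}$ is proper and onto, and its fibers are the
$T_\alpha$-orbits. If $P_J=0$ and $\min_I\mu_i$ is attained $k+1$ times, the stabilizer is a
$k$-torus. If $P_J\neq0$ it is trivial. The map is a submersion where the action is free.
\end{lm}
\begin{pf}
Given $(\nu,p)$, the vector $\mu$ is determined by $t=\min_I\mu_i\ge0$. The modulus of the equation
$G_\alpha=0$ reads
\begin{equation}\label{mod}
\prod_{i\in I}s(\mu_i)-\ep^2\eta_I^2|P_J|^2=0 .
\end{equation}
The left side is $\le0$ at $t=0$, has positive $t$-derivative on $(0,1)$, and equals $1$ for $t\ge1$.
So it has exactly one zero $t$.

Normalize one $\theta_j$, $j\in J$, to be zero. If $t>0$, the equation also fixes
$\sum_{l\notin J}\theta_l$. If $t=0$, it puts no condition on the angles of the nonzero coordinates.
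Either way the solutions form one orbit. When the minimum is attained at least twice, $\eta_I>0$ at
$t=0$, so $t=0$ if and only if $P_J=0$. This gives the stabilizers.

At a free point, choose $i\in I$ with $\mu_i=t$, and vary $z_i$ keeping $(\nu,p,\vartheta)$ and the
other angles fixed. The derivative of $G_\alpha$ in these two real directions is invertible. For $t>0$
this follows from the positive derivative in (\ref{mod}), and for $t=0$ the derivative is a nonzero
multiple of $dz_i$. Hence the map is a submersion.
\end{pf}

Put $\Phi_I=\prod_Is(\mu_i)-\ep^2\eta_I^2$ and
\begin{align*}
B_\alpha&=\Big\{\mu:\ \Phi_I=0,\ \mu_i\ge0\ (i\in I),\ \sum\mu_l=0\Big\},\\
\partial\Delta_\alpha&=\Big\{\mu:\ \min_I\mu_i=0,\ \sum\mu_l=0\Big\}.
\end{align*}
Define $B_*\subset\Delta$ in the same way at level $L$. On these hypersurfaces $B_\alpha$ and $B_*$, each
$\partial_{\mu_i}\Phi_I$ is nonnegative and vanishes if $\mu_i\ge1$. The one belonging to the smallest
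$\mu_i$ is positive; note that if $\mu_i=0$, then $\eta_I=0$, so the other coordinates in $I$ are
$\ge1$. Thus $B_\alpha$ and $B_*$ are smooth and without boundary, and they satisfy (U1)--(U3).

By the argument used for (\ref{mod}), $(\nu,p):B_\alpha\to\R^n$ is a diffeomorphism. The map
$(\nu,p):\partial\Delta_\alpha\to\R^n$ is a homeomorphism. Along a ray from the barycenter of $\Delta$
to $\partial\Delta$, the function $\Phi_{\{1,\dots,d\}}$ goes from $1$ to a value $\le0$, with negative
derivative at each zero. So {\bf $B_*$ is diffeomorphic to the standard $S^n$.}

\section{Lagrangian torus fibration via a Liouville flow}

\subsection{Choice of the Liouville fields}
The {\it skeleton} of a Liouville field is the set of points with bounded forward orbit. Skeleta will
be the fibers over $\Gamma'$, so we first change $\lambda$ by exact forms to make them isotropic.

A Liouville domain is a compact exact symplectic manifold whose Liouville field points strictly
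outward along the boundary. Its completion is obtained by attaching the positive half of the
symplectization of the boundary. Call two completions with torus actions {\it equivalent} if some
equivariant diffeomorphism $\Upsilon$ satisfies $\Upsilon^*\lambda_1=\lambda_0+dg$, with $g$ invariant
and compactly supported. The next lemma is standard; see \cite{SS} and \cite[Chapter 11]{CE}.

\begin{lm}\label{homotopy}
In a smooth family of Liouville domains with a torus action preserving the Liouville forms, all
completions are equivalent.
\end{lm}
\begin{pf}
Trivialize the family equivariantly. Gray's isotopy of the boundary lifts to an identification of the
cylindrical ends, and we extend this equivariantly over the interior. Now $\dot\lambda_t$ has compact
support. Define $v_t$ by $\iota_{v_t}d\lambda_t=-\dot\lambda_t$. Its flow satisfies
$\frac d{dt}\Upsilon_t^*\lambda_t=d\,\Upsilon_t^*(\lambda_t(v_t))$. Gray's field and $v_t$ are
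canonical, hence invariant.
\end{pf}

Let $|I|=k+1\ge2$ and $|J|=m+1\ge3$, and fix $i_0\in I$, $j_0\in J$. Then $T_\alpha=T^k\times T^R$.
Here $T^k$ rotates the $z_i$, and $T^R$ acts freely with moment map $(\mu_r-\mu_{i_0})_{r\in R}$. The
form $\lambda$ descends to the reduction
\[
Y'_\alpha=\{x\in Y_\alpha:\ \mu_r=\mu_{i_0}\ (r\in R)\}/T^R\ \cong\ Y_\alpha/(T^R\times A^0_\alpha).
\]
The $T^R$-bundle over $Y_\alpha'$ has the section $\theta_r=\theta_{j_0}$. We compare $Y'_\alpha$ with the
smooth connected affine variety
\[
W_{k,m}=\{x_0\cdots x_k=1+u_1^d+\dots+u_m^d\}\subset\C^{k+1}\times(\C^*)^m .
\]
Give $M_I$ the holomorphic coordinates $y_i=z_i$ for $i\in I$ and $y_l=e^{\mu_l/d+\ii\theta_l}$ for
$l\notin I$. Let
\[
\widetilde W=\Big\{\prod_ly_l=\ep\sum_{j\in J}y_j^d\Big\}\subset M_I .
\]
Setting $y_{j_0}=1$ and $y_r=1$ for $r\in R$ identifies the quotient of $\widetilde W$ by the
complexification of $S^1\times T^R$ with $W_{k,m}$.

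\begin{lm}\label{crit}
Let $H$ be a smooth function of the $|y_l|^2$, and put $H_l=|y_l|\,\partial H/\partial|y_l|$. Suppose
$H_i\ge0$ for $i\in I$, and that for $j,j'\in J$ the sign of $H_j-H_{j'}$ is that of $|y_j|-|y_{j'}|$.
At a critical point of $H|_{\widetilde W}$, the $H_l$ with $l\notin J$ are all equal, and
$|y_j|^d\le m|y_{j'}|^d$ for all $j,j'\in J$.
\end{lm}
\begin{pf}
There is a Lagrange multiplier $\kappa\in\C$ with $H_l=a_0$ for $l\notin J$ and $H_j=a_0-a_j$ for
$j\in J$, where $a_0=\kappa\prod y_l$ and $a_j=\kappa\ep d\,y_j^d$. These numbers are real, and
$\sum_Ja_j=d\cdot a_0\ge0$. If $\kappa=0$, all $|y_j|$ are equal. Otherwise let $|y_j|$ be the largest
modulus and $|y_{j'}|$ the smallest. Then $a_{j'}$ is the largest of the $a_l$, $l\in J$, so it is
positive. If $a_j>0$ then $|a_j|\le a_{j'}$. If $a_j<0$ then $|a_j|\le ma_{j'}$, because the sum is
nonnegative.
\end{pf}

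Normalize $d^c$ by $d^c\log|y|=d\arg y$. An exhausting strictly plurisubharmonic function $H$ with
compact critical set determines a completion, namely that of a large sublevel set with the form $d^cH$.
Its Liouville field is a gradient of $H$ for the K\"ahler metric defined by $H$.

\begin{lm}\label{stein}
For small $\ep$, $(Y'_\alpha,\lambda)$ is equivalent to the completion determined by a $T^k$-invariant
function $H_0$ of this kind on $W_{k,m}$.
\end{lm}
\begin{pf}
The function $H=\frac12\sum_I\mu_i+\frac1{2d}\sum_{l\notin I}\mu_l^2$ is proper on $M_I$, with
$H_l=\mu_l$ and $d^cH=\lambda$. It is strictly convex and proper in the noncompact directions of each
orbit of the complexification of $S^1\times T^R$. Its minimum on the orbit lies on the zero level
$\{\sum\mu_l=0,\ \mu_r=\mu_{i_0}\}$. So the reduction of $\widetilde W$ is $W_{k,m}$, and $H$ descends
from the zero level to an exhausting K\"ahler potential $H_0$ with $d^cH_0=\lambda$.

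By Lemma~\ref{crit}, at a critical point of $H_0$ all $\mu_l$ with $l\notin J$ equal some $a_0\ge0$, and
the $\mu_j$, $j\in J$, differ by at most $\log m$. Since $\sum\mu_l=0$, we get
$\mu_j\le\log m-|I|a_0/d$. The equation of $\widetilde W$ gives
$a_0^{|I|/2}e^{-|I|a_0/d}\le\ep\sum_Je^{\mu_j}$, so $a_0^{|I|/2}\le\ep d^2$. Thus the critical values
are bounded uniformly for $\ep\le1$.

Choose $r$ above this bound, and so large that $|Z\mu-\mu|\le C_0+1$ implies $ZH>0$ wherever $H\ge r$.
This choice does not depend on $\ep$. By Proposition~\ref{symp}, $Y'_\alpha$ is the completion of
$\{H\le r\}$.

Now take family (C), with
\[
N_t=(1-t)N_I+t\exp\Big(1+\mu^*-\frac1d\sum_{l\notin I}\mu_l\Big).
\]
The zero set of $D_I-\ep N_tP_t$ is $T_\alpha$-invariant. It is $\{G_\alpha=0\}$ for $t=0$ and
$\widetilde W$ for $t=1$. Apply Lemma~\ref{small} on $\{H\le r\}$. For small $\ep$, the parts $\{H\le r\}$
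of the reductions form a smooth family of Liouville domains, and Lemma~\ref{homotopy} applies.
\end{pf}

From now on $\ep\le\ep_0$ is fixed so that Lemma~\ref{stein} holds for all types in question.

\begin{prop}\label{forms}
There are constants $\rho_0\ge1$ and $C>0$, and functions $g_\alpha$ on $Y_\alpha$ invariant under $T_\alpha$
and $A^0_\alpha$, with $g_\alpha=0$ if $|I|=1$ or $|J|\le2$, for which the Liouville fields $Z_\alpha$ of
$\lambda+dg_\alpha$ have the following properties.
\begin{itemize}
\item[\rm(a)] $g_\alpha=g_\gamma$, hence $Z_\alpha=Z_\gamma$, on $U_\gamma^\alpha(\rho_0)$.
\item[\rm(b)] $Z_\alpha\nu=\nu$, and $t_a^*Z_\alpha=Z_\alpha+\partial_a$ for $a\in A^0_\alpha$.
\item[\rm(c)] $|Z_\alpha\mu-\mu|\le C$.
\item[\rm(d)] If $|I|=k+1\ge2$ and $|J|=m+1\ge3$, the skeleton of $Z_\alpha$ is connected and is a finite
union of isotropic submanifolds. It is homeomorphic to $T^{n-k-m}\times\Sigma$, where $\Sigma$ is the
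skeleton of a $T^k$-invariant exhausting strictly plurisubharmonic function on $W_{k,m}$.
\end{itemize}
\end{prop}
\begin{pf}
Property (b) follows from the invariance of $g_\alpha$ and from (\ref{trans}). Property (c) follows from
(a) and (b) by induction. Indeed, $Z_\alpha\mu-\mu$ is translation invariant, hence bounded on a core,
and outside the core it comes from smaller types.

We construct $g_\alpha$ by induction. Let $\alpha$ be as in (d), and suppose that (a) holds with a constant
$\rho$ for all smaller types. By (U2) and (U3), the functions $g_\gamma$ on $U^\alpha_\gamma(\rho)$,
$\gamma<\alpha$, glue to an invariant function outside $K_\alpha(\rho)$. Multiply it by a cutoff depending
on $(\mu_i)_{i\in I}$ and $p$ which vanishes near $K_\alpha(\rho)$ and equals $1$ outside
$K_\alpha(\rho+1)$. Call the result $g'$.

The fields of $\lambda+t\,dg'$, $0\le t\le1$, satisfy a uniform bound as in (c). So they are complete
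and increase $H$ outside a compact subset of $Y'_\alpha$. By Lemmas~\ref{homotopy} and \ref{stein},
$(Y'_\alpha,\lambda+dg')$ is equivalent to the completion determined by $H_0$.

Invariant functions whose critical sets consist of nondegenerate critical orbits are dense among
invariant functions (Wasserman \cite{W}). Make a small compactly supported perturbation of $H_0$ to such
a function $H'$. By Lemma~\ref{homotopy} the equivalence class does not change. So there is a compactly
supported invariant $g$ such that $(Y'_\alpha,\lambda+dg'+dg)$ is isomorphic to the completion determined
by $H'$. Pull $g$ back to $Y_\alpha$ and put $g_\alpha=g'+g$. Then (a) holds with a larger constant.

The skeleton $\Sigma$ of $H'$ is the union of the stable manifolds of finitely many critical orbits. A
tangent vector to a stable manifold stays bounded under the forward flow, while the Liouville form is
multiplied by $e^\tau$. So the form vanishes on each stable manifold, which is therefore isotropic. Also
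$\Sigma$ is a decreasing intersection of connected compact domains, so it is connected. By (b), the
skeleton of $Z_\alpha$ lies in $\nu=0$. It is therefore the trivial $T^R$-bundle over $\Sigma$, and
$|R|=n-k-m$.
\end{pf}

We need a similar field on $B_\alpha$. With $c_l=0$ for $l\notin J$, put
\[
\bar Z_\alpha\mu_l=\mu_l-h\cdot(1-d\cdot c_l),\qquad
h=\frac{\sum_I\mu_i\partial_{\mu_i}\Phi_I}{\sum_I\partial_{\mu_i}\Phi_I}\in[0,1].
\]
This field is tangent to $B_\alpha$. It has properties (a)--(c), after increasing $C$.

\subsection{The limit of the flow}
Let $\phi^\alpha_\tau$ be the flow of $Z_\alpha$, which is complete by (c). Define
$F_\alpha:Y_\alpha\to\partial\Delta_\alpha$ by
\[
F_\alpha(x)=\lim_{\tau\to\infty}e^{-\tau}\mu(\phi^\alpha_\tau x)
=\mu(x)+\int_0^\infty e^{-\tau}(Z_\alpha\mu-\mu)(\phi^\alpha_\tau x)\,d\tau .
\]
It is continuous. Property (b) gives $\phi^\alpha_\tau t_a=t_{e^\tau a}\phi^\alpha_\tau$. Hence
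\begin{equation}\label{F}
|F_\alpha-\mu|\le C,\qquad F_\alpha\phi^\alpha_\tau=e^\tau F_\alpha,\qquad
F_\alpha t_a=F_\alpha+a,\qquad \nu\circ F_\alpha=\nu .
\end{equation}
In particular $F_\alpha^{-1}(0)$ is the skeleton.

Put $\rho=\rho_0+4C$. If $x\in U^\alpha_\gamma(\rho)$, then $e^\tau F_\alpha(x)\in U^\alpha_\gamma(\rho_0+2C)$
for all $\tau\ge0$. So the forward orbit of $x$ stays in $U^\alpha_\gamma(\rho_0)$, and
\begin{equation}\label{local}
F_\alpha=F_\gamma\quad\mbox{on }U^\alpha_\gamma(\rho).
\end{equation}
The field $\bar Z_\alpha$ defines in the same way a map $\bar F_\alpha:B_\alpha\to\partial\Delta_\alpha$
satisfying (\ref{F}) and (\ref{local}).

\begin{lm}\label{base}
$\bar F_\alpha$ is a homeomorphism, and it maps $\{p=0\}$ onto $\{p=0\}$. If $\alpha$ is regular, then
$F_\alpha=\bar F_\alpha\circ\mu$, and $\mu:Y_\alpha\to B_\alpha$ is a smooth bundle of Lagrangian tori.
\end{lm}
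\begin{pf}
In the coordinates $(\nu,p)$, the flow of $\bar Z_\alpha$ is
\[
\dot\nu=\nu,\qquad \dot p=p+d\cdot h(\nu)\,(c_j(p))_{j\in J}.
\]
The map $p\mapsto(c_j)$ is monotone. Indeed, with $c_j'=c'(\mu_j-\mu^*)$, its derivative has the quadratic
form
\[
\sum c_j'v_j^2-\Big(\sum c'_jv_j\Big)^2\Big/\sum c'_j\ \ge0 .
\]
Since $h\ge0$, the Euclidean distance between two solutions with the same $\nu$ grows at least like
$e^\tau$. So $\bar F_\alpha$ is injective. It is proper by (\ref{F}), hence a homeomorphism by invariance
of domain. The flow preserves $\{p=0\}$, and $\bar F_\alpha$ preserves $\nu$.

If $I=\{i\}$, then $Y_\alpha=\{z_i=0\}$ is toric, $B_\alpha=\{\mu_i=0\}$, and both fields are
$\sum\mu_l\partial_{\mu_l}$. If $|J|=1$, then $|P_J|=1$. By Lemma~\ref{orbit}, $\mu:Y_\alpha\to B_\alpha$ is
then the quotient by a free Hamiltonian action of $T_\alpha\cong T^n$. Here $\nu$ is a coordinate system
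on $B_\alpha$, and both flows multiply it by $e^\tau$. In either case $\mu$ intertwines the flows.
\end{pf}

We give $\partial\Delta_\alpha$ the smooth structure of $B_\alpha$, by means of $\bar F_\alpha$. It has global
coordinates $(\nu,\bar p)$, where $\bar p=p\circ\bar F_\alpha^{-1}$. The dilations $b\mapsto e^\tau b$ form a
smooth flow in this structure.

\subsection{Gluing the local fibrations}
Fix $L>2d(\rho+2C)$. Translate $Y_\alpha$, $B_\alpha$, $\partial\Delta_\alpha$, $F_\alpha$ and $\bar F_\alpha$ to
level $L$ by an element of $A_\alpha$, keeping their names. By (\ref{F}) the result does not depend on the
element. Now $\St_\alpha$ is open both in $\partial\Delta$ and in $\partial\Delta_\alpha$. By (U2), (U3) and
(\ref{local}), the restrictions of $F_\alpha$ and $\bar F_\alpha$ to the sets $U^*_\alpha(\rho)$ glue to
continuous maps
\[
F:Y_*\to\partial\Delta,\qquad \bar F:B_*\to\partial\Delta .
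\]

\begin{prop}\label{glue}
$\bar F$ is a homeomorphism. The smooth structure it gives to $\partial\Delta$ agrees on $\St_\alpha$ with
that of $\partial\Delta_\alpha$. For every type there is a symplectomorphism
\[
\Xi_\alpha:F^{-1}(\St_\alpha)\to F_\alpha^{-1}(\St_\alpha),\qquad F_\alpha\circ\Xi_\alpha=F .
\]
In particular, $F$ is a smooth bundle of Lagrangian tori over $\partial\Delta\setminus\Gamma$.
\end{prop}
\begin{pf}
First work at level $0$. Let $\gamma\le\alpha$. If $F_\alpha(x)\in U^\alpha_\gamma(0)$, then by (\ref{F})
$\phi_\tau^\alpha x\in U^\alpha_\gamma(\rho)$ for all large $\tau$, locally uniformly in $x$. So
\[
\Xi_{\gamma\alpha}=\phi^\gamma_{-\tau}\phi^\alpha_\tau:\
F_\alpha^{-1}(U^\alpha_\gamma(0))\to F_\gamma^{-1}(U^\alpha_\gamma(0))\qquad(\tau\gg0)
\]
is well defined and smooth. It is symplectic, since the two conformal factors cancel, and its inverse is
$\phi^\alpha_{-\tau}\phi^\gamma_\tau$. It satisfies $F_\gamma\Xi_{\gamma\alpha}=F_\alpha$ and
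$\Xi_{\delta\gamma}\Xi_{\gamma\alpha}=\Xi_{\delta\alpha}$, and it is the identity on $U^\alpha_\gamma(\rho)$.
It commutes with $A^0_\alpha$, so it also makes sense at level $L$.

Let $x\in F^{-1}(\St_\alpha)$ lie in $U^*_\delta(\rho)$. Then $F(x)\in\St_\alpha\cap\St_\delta=\St_\gamma$, with
$\gamma=\alpha\cap\delta$. Put $\Xi_\alpha=\Xi_{\gamma\alpha}^{-1}\Xi_{\gamma\delta}$ near $x$. By (U2) and the
properties just listed, this does not depend on $\delta$. Given $b\in\St_\alpha$, choose $\delta$ with
$b\in U^*_\delta(\rho+2C)$. Then $F^{-1}(b)=F_\delta^{-1}(b)\subset U_\delta^*(\rho)$, so $\Xi_\alpha$ maps
$F^{-1}(b)$ bijectively onto $F_\alpha^{-1}(b)$. Thus $\Xi_\alpha$ is a symplectomorphism.

The same argument for $\bar Z$ gives diffeomorphisms $\bar F^{-1}(\St_\alpha)\to\bar F_\alpha^{-1}(\St_\alpha)$
over $\St_\alpha$. Lemma~\ref{base} now gives the remaining claims.
\end{pf}

\section{Smoothing the fibration map}

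So far $F$ is only known to be continuous along $F^{-1}(\Gamma)$. Near $\Gamma\setminus\Gamma'$ we will
replace it by an explicit smooth fibration. Along $\Gamma'$ we will keep the fibers and change coordinates
in the base.

\subsection{Strata with two maximal coordinates}\label{two}
Let $Q_k$ be the space obtained from $S^1\times T^k$ by collapsing each of $d$ tori $\{{\rm pt}\}\times T^k$
to a point. For instance, $Q_1$ is the Kodaira fiber $I_d$.

Let $x$ be a critical point of rank $n-2$ of a Lagrangian fibration $f$. Consider the functions pulled back
from the base which are critical at $x$. Their Hessians descend to the four-dimensional symplectic space
$\ker df/(\ker df)^\omega$. The point is a {\it nondegenerate focus-focus point} if these Hessians span the
same space as $|z_1|^2-|z_2|^2$ and $\re(z_1z_2)$, in suitable linear symplectic coordinates.

Let $J=\{j,j'\}$, let $I$ be its complement, and let $\alpha=(I,J)$. Then $p=\mu_j-\mu_{j'}$ and
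$T_\alpha\cong T^{n-1}$. Define $\Lambda:Y_\alpha\to\partial\Delta_\alpha$ by
\[
\nu\circ\Lambda=\nu,\qquad \bar p\circ\Lambda=p .
\]

\begin{lm}\label{explicit}
The map $\Lambda$ is smooth and proper. Its critical points are the points where $T_\alpha$ does not act
freely, and elsewhere its fibers are Lagrangian. If $\bar p=0$ and the smallest entry of $\nu$ occurs
$k+1\ge2$ times, the fiber is homeomorphic to $T^{n-1-k}\times Q_k$. When $k=1$ its critical points are
nondegenerate focus-focus points. All other fibers are tori. Moreover, $\Lambda=F_\alpha$ on
$U^\alpha_\gamma(\rho)$ for every regular $\gamma\le\alpha$.
\end{lm}
\begin{pf}
By Lemma~\ref{orbit}, a fiber is a circle of $T_\alpha$-orbits, parametrized by $\vartheta$. It lies in a level
set of the moment map, so it is Lagrangian where the action is free. The function $P_J$ vanishes exactly when
$p=0$ and $e^{\ii d\vartheta}=-1$. Lemma~\ref{orbit} now gives the critical set and the fibers.

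At a zero of $P_J$, its derivative in $(p,\vartheta)$ is invertible. So near a critical point we can solve
$D_I=\ep N_IP_J$ for $(p,\vartheta)$, and the $z_i$, $i\in I$, are coordinates on $Y_\alpha$. Since $D_I$
vanishes to second order, $dp=d\vartheta=0$ at the point, and $\omega$ is standard there. If exactly two
coordinates vanish, say $z_1$ and $z_2$, then $p=\re(az_1z_2)$ up to third order, with $a\neq0$. One component
of $\nu$ is $|z_1|^2-|z_2|^2$. This is the focus-focus condition.

Finally, on $U^\alpha_\gamma(\rho)$ we have $F_\alpha=F_\gamma=\bar F_\gamma\circ\mu=\bar F_\alpha\circ\mu=\Lambda$.
\end{pf}

\begin{prop}\label{f}
There is a continuous map $f:Y_*\to\partial\Delta$ with the following properties. It is smooth over
$\partial\Delta\setminus\Gamma'$, and it is a bundle of Lagrangian tori over $\partial\Delta\setminus\Gamma$.
Over $\Gamma\setminus\Gamma'$, its fibers and critical points are as in Lemma~\ref{explicit}. Over $\Gamma'$, it
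has the same fibers as $F$. For $S_\delta\subset\Gamma'$, the map $\nu_\delta\circ f$ is smooth near
$f^{-1}(S_\delta)$, where $\nu_\delta$ is the linear map $\nu$ of the type $\delta$.
\end{prop}
\begin{pf}
The open sets $O_J=\{b\in\partial\Delta:\min(b_j,b_{j'})>b_l\mbox{ for }l\notin J\}$ are pairwise disjoint and
cover $\Gamma\setminus\Gamma'$. We modify $F$ over each of them. Since $O_J\subset\St_\alpha$, we may use
$\Xi_\alpha$ and work in $Y_\alpha$, translated back to level $0$. Represent $\nu$ by the vector whose smallest
entry is $0$. Then
\[
O_J=\{|p|<\ell(\nu)\},\qquad \ell(\nu)=L-\sum\nu_l-2\max\nu_l .
\]
Let $\Omega=\{\ell>0\}$. Choose a smooth function $\tau$ on $\Omega$ with $(\rho+2C)e^{-\tau}<\ell/2$. Put
\[
f(x)=e^{-\tau}\Lambda(\phi^\alpha_\tau x),\quad\tau=\tau(\nu(x)),\qquad
V_J=\{\nu\in\Omega,\ |p|\le(\rho+2C)e^{-\tau(\nu)}\}\subset O_J .
\]
Note that $\nu\circ f=\nu$. If either $F_\alpha(x)$ or $f(x)$ lies outside $V_J$, then
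$|p(\phi^\alpha_\tau x)|>\rho$. In that case $f(x)=F_\alpha(x)$, by Lemma~\ref{explicit}. So we may use this formula
on $F^{-1}(O_J)$ and set $f=F$ elsewhere. The fiber over $b\in O_J$ is then the whole of
$\phi^\alpha_{-\tau}\Lambda^{-1}(e^\tau b)$.

Over $O_J$, the map $f$ is $(\nu,\ p\circ\phi^\alpha_{\tau(\nu)})$ followed by a diffeomorphism of
$\Omega\times\R$. The number $\tau$ is constant on each level of $\nu$, and $\phi^\alpha_\tau$ is equivariant and
conformally symplectic. So the fibers and the critical set correspond to those of $\Lambda$. At a critical point,
$p\circ\phi^\alpha_\tau$ vanishes to second order for every fixed $\tau$. Letting $\tau$ vary with $\nu$ therefore
does not change the Hessian, and the focus-focus condition persists.

The closure of $V_J$ adds only points $b$ with $\nu\in\partial\Omega$ and $p=0$. They have at least three maximal
coordinates. The width of $V_J$ tends to zero at $b$, so $f$ is continuous. Suppose $b\notin\Gamma'$. Then $b$ has
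just one zero coordinate $b_i$. Since $\tau\to\infty$ at $\partial\Omega$, for $x$ near $F^{-1}(b)$ with
$\nu(x)\in\Omega$ we have $\phi^\alpha_\tau x\in U^\alpha_\gamma(\rho)$, where $\gamma=(\{i\},J)$. Hence $f=F$ near
$F^{-1}(b)$, and $f$ is a smooth torus bundle there.

Finally let $S_\delta\subset\Gamma'$, with $\delta=(I',J')$. If $J\subset J'$, then $\nu_\delta$ is a function of $\nu$,
so the modification preserves it. If $J\not\subset J'$, the closure of $V_J$ misses $S_\delta$. Thus near
$f^{-1}(S_\delta)$ we have $\nu_\delta\circ f=\nu_\delta\circ F=\nu_\delta\circ\mu\circ\Xi_\delta$, which is smooth.
\end{pf}

\subsection{The remaining strata}
The last step is the classical device of composing with a sufficiently flat function. It works here because the
components of $f$ along each stratum are moment maps, and so are already smooth.

\begin{prop}\label{flat}
There is a homeomorphism $\Theta$ of $\partial\Delta$ such that $\Theta\circ f$ is $C^\infty$. It is a local
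diffeomorphism off $\Gamma'$, and it restricts to a smooth embedding on each stratum.
\end{prop}
\begin{pf}
We treat the strata of $\Gamma'$ one at a time, in order of nondecreasing codimension. The untreated strata always
form a closed set. We maintain three conditions:
\begin{itemize}
\item $\Theta$ fixes the untreated strata pointwise;
\item $\Theta f$ is smooth over their complement;
\item $\nu_\delta\circ\Theta=\nu_\delta$ near each untreated $S_\delta$.
\end{itemize}
They hold at the start, with $\Theta={\rm id}$.

Let $S_\alpha$ be the next stratum. On $\St_\alpha$, split the coordinates $(\nu,\bar p)$ into
$w=(b_r-b_{i_0})_{r\in R}$ and $u=((b_i-b_{i_0})_{i\in I},\bar p)$. Then $S_\alpha$ is an open subset of $\{u=0\}$.
Choose a smooth function $r(w)>0$ on $S_\alpha$ so small that the tube $\{\|u\|\le 2r(w)\}$ lies in $\St_\alpha$, and
that the diameters of its discs tend to $0$ at the boundary of $S_\alpha$. Here $\|\cdot\|$ is a Euclidean norm.

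Let $O$ be the preimage of the open tube under $\Theta f$. On $O$, the component $\nu\circ\Theta f$ is smooth. The
component $\bar p\circ\Theta f$ is smooth away from $f^{-1}(S_\alpha)$. For $q\ge0$, let $\psi_q$ be a smooth
nondecreasing function equal to $0$ on $(-\infty,2^{-q-1}]$ and to $1$ on $[2^{-q},\infty)$. Each map
\[
h_q=\big(\psi_q(\|u\|/r(w))\,\bar p\big)\circ\Theta f
\]
is smooth on $O$, since it vanishes near $f^{-1}(S_\alpha)$. Choose $0<a_q\le2^{-q}$ so that $a_qh_q$ has
$C^q$-norm at most $2^{-q}$ on the $q$-th set of a compact exhaustion of $O$. Then $\sum a_qh_q$ is smooth. Put
\[
\kappa=\frac{\sum a_q\psi_q}{\sum a_q},\qquad
\Theta_\alpha(\nu,\bar p)=\big(\nu,\ \kappa(\|u\|/r(w))\,\bar p\big).
\]
On $(0,\infty)$ the function $\kappa$ is smooth, positive and nondecreasing, and it equals $1$ on $[1,\infty)$. So
$\Theta_\alpha$, extended by the identity, is a homeomorphism of $\partial\Delta$ and a diffeomorphism off
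$\overline{S}_\alpha$. It fixes $S_\alpha$ and all later strata pointwise. Moreover $\Theta_\alpha\Theta f$ is smooth
on $O$.

Let $S_\delta$ be a later stratum. If $\alpha\le\delta$, then $\nu_\delta$ is a function of $\nu$, and $\Theta_\alpha$
preserves it. Otherwise the closure of the tube misses $S_\delta$. So the three conditions hold for
$\Theta_\alpha\Theta$, which is our new $\Theta$.

In the final composite, each factor either fixes the current image of a given stratum pointwise or is a local
diffeomorphism along it. For a stratum outside $\Gamma'$ the second alternative always holds. This gives the last
sentence of the proposition.
\end{pf}

\subsection{Structure of the fibration}
Pull back the smooth structure of $\partial\Delta$ by $\Theta$. Then $\partial\Delta$ is still diffeomorphic to
$B_*\cong S^n$, and $f$ is smooth. Identify $Y_*$ with $X$ by Proposition~\ref{symp}. The fibers over
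$\partial\Delta\setminus\Gamma'$ are described in Proposition~\ref{f}. For $b\in S_\alpha\subset\Gamma'$, the map
$\Xi_\alpha$ followed by translation by $-b$ identifies $f^{-1}(b)$ with the skeleton in
Proposition~\ref{forms}(d). We have proved our main result.

\begin{theorem}\label{main}
Let $X\subset\CP^{n+1}$, $n\ge2$, be a smooth hypersurface of degree $d=n+2$. Let $\omega$ be a K\"ahler form on $X$
whose class is a multiple of the hyperplane class. Then $\partial\Delta$ has a smooth structure, diffeomorphic to the
standard $S^n$ and with every $S_\alpha$ a submanifold, for which there is a $C^\infty$ surjection
$f:X\to\partial\Delta$ with connected fibers and the following properties.
\begin{itemize}
\item[\rm(i)] Over the complement of the codimension two set $\Gamma$, $f$ is a submersion and its fibers are
Lagrangian tori.
\item[\rm(ii)] Over $S_\alpha$ with $|I|=k+1\ge2$ and $|J|=2$, the fiber is homeomorphic to $T^{n-1-k}\times Q_k$. Its
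critical points form $d$ isotropic tori $T^{n-1-k}$, and the rest of the fiber is Lagrangian. On the strata of
codimension two, where $k=1$, all critical points are nondegenerate focus-focus points.
\item[\rm(iii)] Over $S_\alpha$ with $|I|=k+1\ge2$ and $|J|=m+1\ge3$, the fiber is a finite union of isotropic
submanifolds. It is homeomorphic to $T^{n-k-m}\times\Sigma$, where $\Sigma$ is the skeleton of a $T^k$-invariant
exhausting strictly plurisubharmonic function on
\[
\{x_0\cdots x_k=1+u_1^d+\dots+u_m^d\}\subset\C^{k+1}\times(\C^*)^m .
\]
\end{itemize}
\end{theorem}
\hfill$\Box$

\section{Singular fibers of the quintic}

Let $n=3$. Then $\Gamma$ is the graph of \cite[Section 4]{R1}. It has ten vertices $P_{ij}$ at the midpoints of the
edges of $\Delta$, ten vertices $P_{ijk}$ at the barycenters of the triangles, and thirty legs. The set $\Gamma'$
consists of the $P_{ijk}$. By Theorem~\ref{main}, the fiber over a point of a leg is $S^1\times Q_1$, and the fiber
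over $P_{ij}$ is $Q_2$. These are Ruan's types $I_5$ and $III_5$.

His type $II_{5\times5}$ is defined as follows. Glue the opposite sides of a hexagon to get a torus, and take the cover
$T^2$ with group $\Z_5^2$. It is tiled by 25 hexagons. In $T^2\times S^1$, collapse to a point each circle lying over the
graph of the tiling. We show that the skeleton $\Sigma$ can be chosen to be this space.

We use the following theorem of Qin \cite{Q}. Let a proper Morse function, bounded below, have a Morse-Smale gradient.
Then the compactification of each stable manifold by broken trajectories is a closed disc, and the evaluation maps of
these discs are the characteristic maps of a CW structure on the union of the stable manifolds.

Take $J=\{1,2,3\}$, $I=\{4,5\}$ and $w_j=y_j^5$. On $W_{1,2}=\widetilde W/\C^*$ consider
\[
H_1=\log\Big(\frac{(|y_4|^2+|y_5|^2)\,|y_1y_2y_3|}{2\ep}+\sum_{j=1}^3|w_j|\Big)-\frac13\sum_{j=1}^3\log|w_j| .
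\]
This function is exhausting and $S^1$-invariant. Use $y_i(y_1y_2y_3/2\ep)^{1/2}$, $i\in I$, and $v_j=w_j^{1/2}$,
$j\in J$, as local homogeneous coordinates. In them, $H_1$ is a potential of the Fubini-Study metric, so it is strictly
plurisubharmonic.

\begin{prop}\label{neg}
The function $H_1$ may be used in place of $H'$ in the proof of Proposition~\ref{forms}. Its skeleton is homeomorphic to
$II_{5\times5}$.
\end{prop}
\begin{pf}
{\it Step 1: the completion.} The pullback of $(1-t)H_0+tH_1$ to $\widetilde W$ is the restriction of a function on $M_I$
satisfying the hypotheses of Lemma~\ref{crit}. For $H_0$, this function is the minimum of $H$ on the $\C^*$-orbit, and its
logarithmic derivatives are the $\mu_l$ at the minimizing point. So at every critical point we have $|y_4|=|y_5|$ and
$|w_j|\le2|w_{j'}|$. Together with the equation of $\widetilde W$, this confines the critical points to a compact set
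independent of $t$. By Lemma~\ref{homotopy}, $H_0$ and $H_1$ determine equivalent completions.

{\it Step 2: reduction to a surface.} The skeleton $\Sigma$ of $H_1$ lies in the zero level $|y_4|=|y_5|$ of the moment map.
The surface $W'=\{y_4=y_5\}$ is the fixed set of a holomorphic involution preserving $H_1$, so the gradient is tangent to it.
Hence $\Sigma$ is the union of the $S^1$-orbits through the skeleton of $W'$.

The group $\Z_5^2$ acts freely on $W'$ by fifth roots of unity, preserving $H_1$ and the $w_j$. The quotient $V$ is a double
cover of $\{[w]\in\CP^2:w_1w_2w_3\ne0\}$, branched along $\sum w_j=0$. Its covering involution is $-1\in S^1$. Locally $V$ is
the quadric $x^2=\sum v_j^2$ in $\CP^3$, and
\[
H_1=\log\Big(|x|^2+\sum|w_j|\Big)-\frac13\sum\log|w_j| .
\]

{\it Step 3: critical points on $V$.} Normalize $|x|^2+\sum|w_j|=1$. The Lagrange equations are
\[
|x|^2=\kappa x^2,\qquad |w_j|-\tfrac13=-\kappa w_j\qquad(\kappa\in\C).
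\]
So $\kappa w_j$ is real and $|w_j|(1\pm|\kappa|)=\frac13$, the sign being that of $\kappa w_j$. If $x\ne0$, then $|\kappa|=1$ and
all signs are positive. If $x=0$, then $\sum w_j=0$, so either $\kappa=0$ or exactly one sign is negative. This leaves the
following points. In (1) and (3) we write $w_j=e^{a_j+\ii\varphi_j}$ with $\sum a_j=0$.
\begin{itemize}
\item[(1)] The two points with $x=0$ and $|w_1|=|w_2|=|w_3|$. There $(x,a)$ are coordinates, and the quadratic part of $H_1$ is
$\frac13|x|^2+\frac16\|a\|^2$. These are minima.
\item[(2)] The point $[w]=[1:1:-2]$ and its two permutations. With $w=(1+\xi,\,1-\xi,\,x^2-2)$, the quadratic part is
\[
\tfrac13(\re\xi)^2-\tfrac1{12}(\im\xi)^2+\tfrac14|x|^2-\tfrac1{12}\re(x^2).
\]
These are saddles of index one.
\item[(3)] The two points over $[w]=[1:1:1]$. With $\sum\varphi_j=0$, the quadratic part is
$\frac16\|a\|^2-\frac1{12}\|\varphi\|^2$. These have index two.
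\end{itemize}
The critical values are $\log3<\frac53\log2<\log6$.

{\it Step 4: trajectories.} Apply Lemma~\ref{field} to $G=x^2-\sum v_j^2$, with $L=1$ and $b=(0,\frac13,\frac13,\frac13)$. It gives
\[
Z(\arg w_j)=2\im(\bar a\,w_j/|w_j|),
\]
where $a$ is the function in (\ref{Z}), the same for all $j$. So {\bf the three closed walls $\{w_j/w_l>0\}$ are invariant under the
flow.} Each wall contains one saddle and no minimum. Near its saddle the wall is $\{\im\xi=0\}$, and the Hessian is positive on it.
Hence the unstable manifold of that saddle is an open subset of the wall. In particular, no trajectory joins two saddles.

The branch curve $\{x=0\}$ is invariant and contains the stable manifolds of the saddles. Complex conjugation exchanges the two
halves of each such stable manifold, and it exchanges the two minima. So these stable manifolds are three edges $e_1,e_2,e_3$,
each running from the first minimum to the second.

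Near a point of index two, $\varphi$ is a coordinate system on its stable manifold. The walls meet this manifold transversally,
along the three lines $\varphi_j=\varphi_l$. These lines consist of six trajectories, and each must come from the saddle in its wall.
No other trajectory of this manifold comes from a saddle. Thus the flow is Morse-Smale. By Qin's theorem, each $2$-cell is attached
along a closed edge path which runs through $e_1,e_2,e_3$ twice in cyclic order. Such a path is
$e_1e_2^{-1}e_3e_1^{-1}e_2e_3^{-1}$, up to orientation and starting point.

{\it Step 5: the skeleton.} The covering involution of $V$ fixes the edges and exchanges the two $2$-cells. So the quotient of the
skeleton of $V$ is a hexagon with opposite sides glued. The space $\Sigma/S^1$ is a connected $\Z_5^2$-cover of this torus, hence the
torus with 25 hexagons. The circle fixes the points over the graph. Over each open hexagon it acts freely, and a $2$-cell of $W'$
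is a section. So $\Sigma$ is obtained from the graph by attaching 25 copies of $D^2\times S^1$ through the projections
$\partial D^2\times S^1\to\partial D^2$. This is $II_{5\times5}$.

The form $d^cH_1$ vanishes on the stable manifolds in $W'$ and on the circle orbits in $\Sigma$. So all pieces of $\Sigma$ are isotropic.
\end{pf}

By the Lefschetz theorem, every K\"ahler class on a quintic threefold is a multiple of the hyperplane class. We obtain the following.

\begin{theorem}\label{quintic}
Every smooth quintic threefold, with any K\"ahler form, has a $C^\infty$ Lagrangian torus fibration $f:X\to S^3$ whose singular locus is
the trivalent graph $\Gamma$.
\begin{itemize}
\item[\rm(i)] Over the thirty legs, the fibers are of type $I_5$, with five circles of nondegenerate focus-focus points.
\item[\rm(ii)] Over the ten vertices $P_{ij}$, the fibers are of type $III_5$, with exactly five critical points.
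\item[\rm(iii)] Over the ten vertices $P_{ijk}$, the fibers are of type $II_{5\times5}$.
\end{itemize}
Outside the ten fibers in {\rm(iii)}, $f$ has no critical points other than those listed.
\end{theorem}
\hfill$\Box$

\section{Comparison}

Theorem~\ref{quintic} realizes by a $C^\infty$ map the fibration described conjecturally in \cite[Section 5]{R1}. The fibration of
\cite[Theorem 3.1]{R1} has a singular locus of codimension one. That of \cite{R2} has the same singular locus and fiber types as ours,
but is only piecewise smooth. In particular, Theorem~\ref{quintic} confirms the guess made in \cite[Section 2]{R2}. Unlike in \cite{CM},
the graph is not thickened, there are no discs in the base over which the map fails to be smooth, and the total space is the quintic with
its own symplectic form. The negative vertex of \cite{EM} is a local model, whereas ours are fitted into a compact Calabi-Yau manifold.

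For $n\ge4$ we know of no written construction of a Lagrangian torus fibration of the whole hypersurface with singular locus of codimension
two, even a continuous one. We recall that Mak, Matessi, Ruddat and Zharkov have announced work on Lagrangian fibrations of Calabi-Yau
hypersurfaces. We have not seen a written account, and it may overlap with the continuous fibration of Section 3.

The result has two limits. First, the $\bar p$-components of $f$ vanish to infinite order along the fibers over $\Gamma'$. So $f$ has smooth
local sections near every point of $\partial\Delta\setminus\Gamma'$, but not near points of $\Gamma'$. The stronger notion of smoothness
in \cite[Section 2]{R2}, which asks for such sections, thus holds exactly off this set of codimension three. For the quintic, we do not know
whether $f$ can be made a submersion on the smooth part of the ten fibers of type $II_{5\times5}$. Second, the fibers are not claimed to be
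special Lagrangian. Joyce \cite{J} argues that special Lagrangian fibrations should in general be neither smooth nor singular only in
codimension two.

\end{document}
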